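\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\OG}{\mathsf{O}}

\begin{document}

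\title[Automorphisms and the volume of their graphs]{Automorphisms of parabolic geometries and the volume of their graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a quantitative Ferrand--Obata theorem that holds in every rank. Consider a closed manifold with a conformal structure of any signature or, more generally, a parabolic geometry with simple model. Unless it is uniformized by the model flag manifold, the norm of each automorphism is at most exponential in the volume of its graph. The exponential bound is sharp. The same proof applies to spacetimes without observer horizons. There it gives the Lichnerowicz conjecture of Garc\'ia-Heveling and Zeghib, and an analogue for all such parabolic geometries.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By the theorem of Ferrand and Obata \cite{Fer,Oba}, the round sphere is the only closed Riemannian manifold with non-compact conformal group. Schoen proved the CR analogue \cite{Sch}, and Frances extended the result to regular parabolic geometries of real rank one \cite{FraENS}. In higher rank the statement is false. Closed Lorentzian manifolds with essential conformal group come in infinitely many topological types \cite{FraMA}. In signature $(p,q)$ with $p,q\geq2$ they need not even be conformally flat \cite{FraTG}, and similar examples exist for many other parabolic geometries \cite{Eri,Ald}.

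Garc\'ia-Heveling and Zeghib \cite{GZ} suggested that a global condition can take the place of rank one. They conjectured that the Einstein static universe is the only causal spacetime without observer horizons whose conformal group is essential. We show that one quantity governs both this conjecture and the Riemannian theorem, and that it does so in every rank. It is the volume of the graph $\Gamma_f\subset M\times M$ of an automorphism $f$, measured with an auxiliary Riemannian metric.

We write $\|f\|$ for the supremum norm of $f$ on the adjoint tractor bundle. This is a proper function on the automorphism group, and up to a constant it bounds the differentials of $f$ and $f^{-1}$. We say that $M$ is \emph{uniformized} by the model flag manifold $X$ if it is flat and the developing map $\tilde M\to X$ is a covering.

\begin{theorem}\label{thm:intro1}
Let $M$ be a closed connected manifold with a parabolic geometry whose model has simple Lie algebra, for instance a conformal structure of any signature in dimension at least three. If $M$ is not uniformized by the model, then there is a constant $C$ such that
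\begin{equation}\label{eq:main}
\log\|f\|\leq C\,\vol(\Gamma_f)\qquad\text{for all } f\in\Aut(M).
\end{equation}
In particular, $f\mapsto\vol(\Gamma_f)$ is a proper function on $\Aut(M)$.
\end{theorem}

The geometry is only assumed smooth, and nothing is assumed about the group, its fixed points or its dynamics. For a Riemannian conformal map with $f^*g=e^{2\varphi}g$, one has
\[
\vol(\Gamma_f)=\int_M(1+e^{2\varphi})^{n/2}\leq 2^{n/2}\vol(M).
\]
So \eqref{eq:main} contains the Ferrand--Obata theorem for $n\geq3$, since non-trivial quotients of the sphere have compact conformal group.

The logarithm is optimal. On the non-flat manifolds of \cite{FraTG}, and on Lorentzian Hopf manifolds, there are automorphisms for which $\log\|f^k\|$ and $\vol(\Gamma_{f^k})$ both grow linearly (Example~\ref{ex:sharp}). These counterexamples to the higher rank Ferrand--Obata statement therefore have the slowest volume growth that is possible.

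We deduce Theorem~\ref{thm:intro1} from a criterion that does not need compactness (Theorem~\ref{thm:tame}). The absence of observer horizons verifies that criterion directly.

\begin{theorem}\label{thm:intro2}
Let $M$ be a connected parabolic geometry with simple model and of dimension at least two. Let $\mathcal G\subset\Aut(M)$ be a closed subgroup that preserves a spatially compact cone structure without observer horizons. Then $\mathcal G$ acts properly, or $M$ is uniformized by the model.
\end{theorem}

We also obtain the following consequences.
\begin{itemize}
\item The conjecture of \cite{GZ} holds in dimension at least three (Theorem~\ref{thm:NOH}).
\item There is a growth gap. If $M$ is closed and not uniformized, and $f$ does not lie in a compact group, then $\max_{j\leq k}\vol(\Gamma_{f^j})\geq c\log k$ (Corollary~\ref{cor:gap}).
\item On a closed Lorentzian manifold that is not a quotient of the Einstein static universe, $\log\|f\|$ is bounded linearly by the $W^{1,1}$ norms of $f$ and $f^{-1}$ (Corollary~\ref{cor:lor}). On class A spacetimes it is bounded by the action on cohomology (Corollary~\ref{cor:classA}).
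\end{itemize}
We do not settle the Lichnerowicz conjecture for all closed Lorentzian manifolds, because \eqref{eq:main} gives no information about sequences with large graphs.

Several ideas come from earlier work. Graph volume as a measure of compactness is due to Fujiki and Lieberman in K\"ahler geometry \cite{Fuj,Lie}. Limits of graphs were brought into Lorentzian dynamics by D'Ambra, Gromov and Zeghib \cite{DG,Zeg}. Following automorphisms along developed curves is the method of Frances and Melnick \cite{FraENS,FraAIF,FMtop}. Our way of killing the curvature is a real counterpart of the argument of McKay and Biswas--McKay along rational curves \cite{McK,BM}. The main new step is Lemma~\ref{lem:key}: an automorphism with small graph hardly changes the size of the parallel transport along any curve, however long.

\section{Preliminaries}

\subsection{Parabolic geometries}\label{sec:par}

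Let $G$ be a Lie group with finitely many components and simple Lie algebra $\g$, whose adjoint representation has finite kernel. Let $P$ be a closed subgroup whose Lie algebra $\p$ is a proper parabolic subalgebra. The model $X$ is the orbit of $\p$ under the group $\Int(\g)$ of inner automorphisms. It is compact and connected, with $T_\q X=\g/\q$.

A \emph{parabolic geometry} on a connected $n$-manifold $M$ is a Cartan geometry $(\hat M,\omega)$ of type $(G,P)$. We need neither regularity nor normality. A conformal structure of signature $(p,q)$ with $p+q\geq3$ defines one with $\g=\mathfrak{so}(p+1,q+1)$, and its automorphisms are the conformal transformations. See \cite[\S1.5 and \S1.6]{CS} for this and for what follows.

The adjoint tractor bundle $\A=\hat M\times_P\g$ is a bundle of Lie algebras. We identify it with its dual by the Killing form. There is a surjection $\pi\colon\A\to TM$ with kernel $\cP=\hat M\times_P\p$, and a connection $\nabla$ that preserves the bracket and satisfies
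\begin{equation}\label{eq:bracket}
\nabla_{\pi W}U\equiv[W,U]\mod\cP\qquad\text{for } W\in\A \text{ and sections } U \text{ of }\cP .
\end{equation}
The curvature of $\nabla$ is given by a section $\kappa$ of $\Lambda^2\A^*\otimes\A$ with $\kappa(\cP,\cdot)=0$. The geometry is \emph{flat} if $\kappa=0$.

Curves are piecewise smooth, and $\tau_c$ denotes parallel transport along $c$. Let $X_x$ be the orbit of $\cP_x$ under $\Int(\A_x)$. The \emph{development} of a curve $c$ starting at $x$ is the curve $t\mapsto\tau_{c|[0,t]}^{-1}(\cP_{c(t)})$ in $X_x$. Every sufficiently short curve in $X_x$ starting at $\cP_x$ is the development of a unique curve, of comparable length. This is uniform for $x$ in a compact set. In the flat case, development from a base point $x_0$ defines the developing map $D\colon\tilde M\to X_{x_0}$, a local diffeomorphism.

Fix a smooth field of Cartan involutions on $\A$. It gives Euclidean norms on $\A$ and on $TM=\A/\cP$, and a Riemannian metric on each $X_x$. An isomorphism $g$ between two fibers satisfies $\|g^{-1}\|=\|g\|\geq1$. For curves in a given compact set,
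\begin{equation}\label{eq:transport}
\|\tau_c\|\leq e^{C\ell(c)},
\end{equation}
where $\ell$ denotes length.

An automorphism $f$ induces isomorphisms $f_x\colon\A_x\to\A_{f(x)}$ that respect $\cP$, $\pi$ and $\nabla$. Thus, for a curve $c$ from $x$ to $y$,
\begin{equation}\label{eq:equiv}
f_y\,\tau_c=\tau_{fc}\,f_x .
\end{equation}
For closed $M$ we set $\|f\|=\max_x\|f_x\|$. The Lie group $\Aut(M)$ acts properly on $\hat M$, since it preserves a parallelism \cite[I.3]{Kob}. We use this in the following form.

\begin{proposition}\label{prop:proper}
If $x_k$ and $f_k(x_k)$ stay in a compact set and $\|(f_k)_{x_k}\|$ is bounded, then $(f_k)$ has a convergent subsequence in $\Aut(M)$.
\end{proposition}

\subsection{Flag manifolds}

\begin{lemma}\label{lem:span}
For each $\q\in X$, the $\q$-module $\g$ has a unique minimal non-zero submodule $\q^{\min}\subset\q$. If $\q$ ranges over a non-empty open subset of $X$, the spaces $\q^{\min}$ span $\g$.
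\end{lemma}

\begin{proof}
Choose a grading $\g=\g_{-r}\oplus\dots\oplus\g_r$ with $\q=\g_{\geq0}$. A non-zero submodule $\mathfrak m$ is graded, because the grading element lies in $\q$. The space generated from $\mathfrak m$ by $\g_{<0}$ is an ideal, hence equals $\g$. Comparing the parts of degree $r$ gives $\g_r\subset\mathfrak m$, so $\q^{\min}=\g_r$.

A linear form that kills $\q^{\min}$ on an open set does so on all of $X$, by analyticity. The span over all of $X$ is a non-zero ideal.
\end{proof}

Fix a Cartan involution of $\g$, a closed Weyl chamber $\mathfrak a^+\subset\mathfrak a$, and a unit vector $Z$ in the root space of the lowest restricted root. By the Cartan decomposition, an isomorphism $g$ from $\g$ to a fiber of $\A$ can be written as $g=m'e^{\ad H}m^{-1}$, with $H\in\mathfrak a^+$, with $m,m'$ isometric, and with $m\in\Int(\g)$. Then
\begin{equation}\label{eq:KAK}
|g\,mZ|=\|g\|^{-1}.
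\end{equation}

For $H\in\mathfrak a^+$, write $\g=\mathfrak n^-\oplus\mathfrak l\oplus\mathfrak n^+$ according to the sign of the eigenvalues of $\ad H$. Let $N^\pm=\exp\ad\mathfrak n^\pm$, and let $F\subset X$ be the fixed set of the flow $h^t=e^{t\ad H}$.

\begin{proposition}[{\cite[\S\S3--4]{DKV}}]\label{prop:DKV}
\leavevmode
\begin{enumerate}
\item $X=N^-F=N^+F$. If $H'\in\mathfrak a$ centralizes $\mathfrak l$, then $e^{\ad H'}$ fixes $F$ pointwise.
\item There is a continuous function $\phi\colon X\to\R$ that takes finitely many values on $F$ and increases strictly along the non-constant orbits of $h^t$.
\end{enumerate}
\end{proposition}

Near a point $c\in F$, exponentiating an $\ad H$-invariant complement of the stabilizer gives coordinates $(x^-,x^0,x^+)$ in which $h^t$ is linear and diagonal. The three coordinate subspaces are tangent at $c$ to the orbits of $\mathfrak n^-$, $\mathfrak l$ and $\mathfrak n^+$.

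\section{Tame sequences of automorphisms}

This section contains the criterion behind both theorems of the introduction. Here $M$ need not be compact. Fix $x_0\in M$ and identify $(\A_{x_0},X_{x_0})$ with $(\g,X)$.

\begin{definition}\label{def:tame}
A sequence $(f_k)$ in $\Aut(M)$ is \emph{tame} if $\lambda_k:=\|(f_k)_{x_0}\|\to\infty$ and, for each compact $K\subset M$, there are a compact $K'\subset M$ and numbers $L_k=o(\log\lambda_k)$ such that:
\begin{enumerate}
\item[(i)] $f_k(K)$ and $f_k^{-1}(K)$ lie in $K'$;
\item[(ii)] $\int_K\big(\|Df_k\|+\|Df_k^{-1}\|\big)\leq L_k$;
\item[(iii)] any two points of $K$ are joined by a curve $d$ in $K'$ with $\ell(d)+\ell(f_kd)\leq L_k$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:tame}
If $M$ has a tame sequence of automorphisms, then $M$ is uniformized by $X$.
\end{theorem}

Fix a tame sequence. We call a quantity depending on $k$ \emph{moderate} if it is at most $\lambda_k^{o(1)}$. By \eqref{eq:transport}, the transports along the curves $d$ and $f_kd$ in (iii) are moderate.

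\subsection{Parallel transport}

\begin{lemma}\label{lem:key}
Let $K\subset M$ be compact. The ratio $\|\tau_{f_kc}\|/\|\tau_c\|$ and its inverse are moderate, uniformly over all curves $c$ with endpoints in $K$.
\end{lemma}

\begin{proof}
Let $\mathsf H_x\subset\mathrm{End}(\A_x)$ be the linear span of the full holonomy group at $x$. These spaces form a parallel subbundle. Conjugation by $(f_k)_x$ is a linear isomorphism $\sigma_{k,x}\colon\mathsf H_x\to\mathsf H_{f_k(x)}$, which takes the holonomy of a loop to the holonomy of its image. We first show that $\sigma_{k,x}^{\pm1}$ are moderate, uniformly for $x$ in compact sets. By \eqref{eq:equiv} and (iii), the norms at two points of a compact set differ by a moderate factor. So, for each sign, it suffices to find one bounded sequence of points at which the norm is moderate.

Choose loops $c_1,\dots,c_m$ at $x_0$ whose holonomies form a basis of $\mathsf H_{x_0}$. Choose a smooth family of diffeomorphisms $\psi_s$, for $s$ in a small closed ball $B\subset\R^N$, such that $\psi_0$ is the identity and $s\mapsto\psi_s(x)$ is a submersion for each $x$ on these loops. If $B$ is small, the holonomies of the loops $\psi_sc_j$ form a basis of $\mathsf H_{\psi_s(x_0)}$ that depends continuously on $s\in B$. By Fubini's theorem and (ii),
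\[
\int_B\sum_j\ell(f_k\psi_sc_j)\,ds=o(\log\lambda_k).
\]
Hence there is $s_k\in B$ for which all the loops $f_k\psi_{s_k}c_j$ have length $o(\log\lambda_k)$. They lie in a compact set, so their holonomies are moderate. Thus $\sigma_{k,x}$ is moderate at $x=\psi_{s_k}(x_0)$. The same argument for $f_k^{-1}$ shows that $\sigma_{k,x}^{-1}$ is moderate at some point $x=f_k^{-1}\psi_{s'_k}(x_0)$. These points are bounded by (i).

Now let $c$ go from $x$ to $y$, and choose $d$ from $x$ to $y$ as in (iii). Then $\tau_d^{-1}\tau_c\in\mathsf H_x$, and
\[
\tau_{f_kd}^{-1}\,\tau_{f_kc}=\sigma_{k,x}\big(\tau_d^{-1}\tau_c\big).
\]
Since $\tau_d^{\pm1}$, $\tau_{f_kd}^{\pm1}$ and $\sigma_{k,x}^{\pm1}$ are moderate, the lemma follows.
\end{proof}

By \eqref{eq:KAK}, there are isometric elements $m_k\in\Int(\g)$ such that the unit vectors $Z_k=m_kZ$ satisfy $|(f_k)_{x_0}Z_k|=\lambda_k^{-1}$. After passing to a subsequence, $Z_k\to Z_\infty$. For a fixed curve $\gamma$ from $x_0$ to a point $x$, Lemma~\ref{lem:key} and \eqref{eq:equiv} give
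\begin{equation}\label{eq:contract}
\|(f_k)_x\|\leq\lambda_k^{1+o(1)},\qquad |(f_k)_x\tau_\gamma Z_k|\leq\lambda_k^{-1+o(1)}.
\end{equation}
Let $\cZ_x\subset\A_x$ be the span of the vectors $\tau_\gamma Z_\infty$, over all such curves $\gamma$. Then $\cZ$ is a non-zero parallel subbundle of $\A$.

\subsection{Flatness}

An \emph{invariant tensor} is an $\Aut(M)$-invariant smooth section $s$ of some $\A^{\otimes d}$. The curvature $\kappa$ is one. If $s$ is one, so is the tensor $\nabla s$ defined by $(\nabla s)(W)=\nabla_{\pi W}s$.

\begin{lemma}\label{lem:Z}
If $s$ is an invariant tensor and $W\in\cZ$, then $\nabla_{\pi W}s=0$.
\end{lemma}

\begin{proof}
Fix $\gamma$ as above and put $W_k=\tau_\gamma Z_k\in\A_x$. Let $c'_k$ be the curve starting at $f_k(x)$ that solves
\[
\dot c'_k=\pi(W'_k),\qquad\nabla_{\dot c'_k}W'_k=0,\qquad W'_k(0)=(f_k)_xW_k .
\]
By \eqref{eq:contract} and (i), it exists on $[0,T_k]$ with $T_k=\lambda_k^{1/2}$, and its length tends to zero. The curve $c_k=f_k^{-1}c'_k$ starts at $x$ with velocity $\pi W_k$, and stays in a compact set by (i). By Lemma~\ref{lem:key}, the transports along its initial segments are uniformly moderate. So the function
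\[
S_k(t)=\tau_{c_k|[0,t]}^{-1}\,s(c_k(t))\in\A_x^{\otimes d}
\]
is moderate on $[0,T_k]$.

By invariance, $(f_k)_xS_k$ is the corresponding function for $c'_k$. Its $j$-th derivative is the transport of $(\nabla^js)(W'_k,\dots,W'_k)$, which is $O(|W'_k(0)|^j)$. Hence \eqref{eq:contract} gives $|S_k^{(j)}|\leq\lambda_k^{d-j+o(1)}$. Take $j=2d+1$. Then $S_k$ differs on $[0,T_k]$ by at most $\lambda_k^{-1/2+o(1)}$ from its Taylor polynomial of degree $2d$ at $0$, and that polynomial is therefore moderate on $[0,T_k]$.

A polynomial $Q$ of bounded degree satisfies $|Q'(0)|\leq CT^{-1}\max_{[0,T]}|Q|$. We conclude that
\[
|\nabla_{\pi W_k}s|=|S_k'(0)|\leq\lambda_k^{-1/2+o(1)}\longrightarrow0,
\]
and $W_k\to\tau_\gamma Z_\infty$.
\end{proof}

\begin{proposition}\label{prop:flat}
The geometry is flat.
\end{proposition}

\begin{proof}
Let $\cM_x$ be the space of $W\in\A_x$ such that $\nabla_{\pi W}s=0$ for every invariant tensor $s$. It contains $\cP_x$, and it contains $\cZ_x$ by Lemma~\ref{lem:Z}.

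We claim that $\cM_x$ is a $\cP_x$-submodule. Let $W\in\cM_x$, let $U$ be a section of $\cP$, and differentiate the identity $(\nabla s)(U)=0$ in the direction $\pi W$. Since $\nabla s$ is itself invariant, its derivative in this direction vanishes. So $(\nabla s)(\nabla_{\pi W}U)=0$ for all $s$, and $[W,U]\in\cM_x$ by \eqref{eq:bracket}.

If $\cM_x\neq\A_x$, its orthogonal space for the Killing form is a non-zero submodule, so it contains $\cP_x^{\min}$. In particular $\cZ_x\perp\cP_x^{\min}$. Suppose that this holds on a neighborhood of $x$. Because $\cZ$ is parallel, developing short curves from $x$ shows that $\cZ_x\perp\q^{\min}$ for all $\q$ near $\cP_x$ in $X_x$. This contradicts Lemma~\ref{lem:span}.

Thus $\cM_x=\A_x$ on a dense set, and $\kappa$ is parallel. As $\kappa(\cP,\cdot)=0$ everywhere, developing short curves gives $\kappa_x(\q,\cdot)=0$ for all $\q$ near $\cP_x$. By Lemma~\ref{lem:span} again, $\kappa_x=0$.
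\end{proof}

\subsection{Completeness}

\begin{proposition}\label{prop:cover}
The developing map $D\colon\tilde M\to X$ is a covering.
\end{proposition}

\begin{proof}
We regard a point $\tilde x\in\tilde M$ as a homotopy class of curves from $x_0$, with transport $\tau_{\tilde x}$. Choose curves $e_k$ from $x_0$ to $f_k(x_0)$, of bounded length and in a compact set. They define lifts $\tilde f_k[c]=[e_k*f_kc]$, which satisfy
\[
D\tilde f_k=p_kD,\qquad p_k=\tau_{e_k}^{-1}(f_k)_{x_0},\qquad|p_kZ_k|\leq C\lambda_k^{-1}.
\]
Call a sequence of sets $B_k\subset\tilde M$ \emph{moderate} if their projections lie in one compact subset of $M$ and $\sup_{B_k}\|\tau_{\tilde x}\|$ is moderate. By (i) and Lemma~\ref{lem:key}, the maps $\tilde f_k^{\pm1}$ take moderate sequences of sets to moderate sequences of sets.

Consider a sequence of continuous paths $g_k\colon[-1,1]\to\Int(\g)$ with $g_k(0)=1$. We say that it \emph{acts} if, for each moderate sequence $(B_k)$, there are continuous maps $\Psi_k\colon[-1,1]\times B_k\to\tilde M$ for large $k$, with moderate images, such that
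\[
\Psi_k(0,\tilde x)=\tilde x,\qquad D\Psi_k(t,\tilde x)=g_k(t)D\tilde x .
\]
We call it \emph{liftable} if both $(g_k)$ and $(g_k^{-1})$ act.

\medskip
\textbf{Claim 1.} \textit{The following rules hold.
\begin{enumerate}
\item[(a)] If $\sup_t\|g_k(t)-1\|\leq\lambda_k^{-\epsilon}$ for some $\epsilon>0$, then $(g_k)$ is liftable.
\item[(b)] Pointwise products of liftable sequences are liftable.
\item[(c)] If $(p_kg_kp_k^{-1})$ is liftable, so is $(g_k)$.
\item[(d)] If $(a_k)$ and $(g_k)$ are liftable, so is $t\mapsto a_k(1)g_k(t)a_k(1)^{-1}$.
\end{enumerate}}

Near a point $\tilde x$ over $x$, we have $D=\tau_{\tilde x}^{-1}D_x$, where $D_x$ is the developing map based at $x$. For $x$ in a compact set, $D_x$ has an inverse on a ball of fixed radius, and transport is bounded there. In case (a), $\tau_{\tilde x}g_k(t)\tau_{\tilde x}^{-1}\to1$ uniformly on moderate sets, so this inverse provides $\Psi_k$.

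For (b), compose the lifts. For (c), conjugate the lift by $\tilde f_k$. For (d), compose the lifts of $a_k(1)^{-1}$, $g_k(t)$ and $a_k(1)$. At $t=0$ this composition is the identity, because the composed lifts of $a_k(s)^{-1}$ and $a_k(s)$ give a continuous lift of a constant path in $s$.

\medskip
The vector $Z$ is nilpotent, so it belongs to an $\mathfrak{sl}_2$-triple $(Z,H,\bar Z)$. Write
\[
u(t)=e^{t\ad Z},\qquad\bar u(t)=e^{t\ad\bar Z},\qquad a(\mu)=e^{(\log\mu)\ad H}.
\]
For $g\in\Int(\g)$, let $g^\sharp=m_kgm_k^{-1}$. Put $T=\lambda_k^{1/2}$, $\eta=\lambda_k^{-1/4}$ and $\mu(t)=1+t^2T\eta$.

\medskip
\textbf{Claim 2.} \textit{The sequence of paths $t\mapsto a(\mu(t))^\sharp$ is liftable.}

Multiplying $2\times2$ matrices gives
\[
a(\mu(t))=\bar u\big(-t\eta/\mu(t)\big)\;u(tT)\;\bar u(t\eta)\;u\big(-tT/\mu(t)\big).
\]
Apply $\sharp$. The two factors $\bar u^\sharp$ are liftable by (a). The two factors $u^\sharp$ come within $O(\lambda_k^{-1/2})$ of the identity when conjugated by $p_k$, so they are liftable by (a) and (c). Now use (b).

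\medskip
\textbf{Claim 3.} \textit{The set $S$ of those $W\in\g$ for which $t\mapsto(e^{t\ad W})^\sharp$ is liftable spans $\g$.}

Let $W$ be an eigenvector of $\ad H$ with eigenvalue $j\neq0$, necessarily an integer. Put $\mu=\mu(1)>\lambda_k^{1/4}$. Then $e^{t\ad W}$ is the conjugate of $\exp(t\mu^{-|j|}\ad W)$ by $a(\mu)^{\pm1}$. So $W\in S$, by (a), (d) and Claim~2. These eigenvectors generate a non-zero ideal as a subalgebra, so their exponentials generate $\Int(\g)$. By (d), $S$ is invariant under these exponentials. Its span is therefore a non-zero ideal.

\medskip
\textbf{End of proof.} Choose a basis $W_1,\dots,W_N$ of $\g$ inside $S$. The map
\[
w(t_1,\dots,t_N)=e^{t_1\ad W_1}\cdots e^{t_N\ad W_N}
\]
is a diffeomorphism near $0$. By compactness of $X$, there is $r>0$ such that, for every $z\in X$, the map $t\mapsto w(t)z$ has a continuous section over the ball $B(z,r)$ that sends $z$ to $0$. The same $r$ works for $w^\sharp$, because $m_k$ is an isometry of $X$.

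Fix $\tilde x\in\tilde M$. The constant sequence $\{\tilde x\}$ is moderate. So, for large $k$, the map $t\mapsto w(t)^\sharp D\tilde x$ has a continuous lift to $\tilde M$ through $\tilde x$. Hence $D$ has a section over $B(D\tilde x,r)$ through $\tilde x$. As $r$ does not depend on $\tilde x$, the map $D$ is a covering.
\end{proof}

Propositions~\ref{prop:flat} and~\ref{prop:cover} prove Theorem~\ref{thm:tame}.

\section{The volume of graphs}

A bound on $\vol(\Gamma_f)$ gives condition (ii) of Definition~\ref{def:tame} at once. To obtain (iii), we must show that graphs have no long thin parts.

\subsection{Graphs in the model}

For $g\in\Int(\g)$, let $d_g$ be the length metric on $X$ in which a curve $c$ has the length of $(c,gc)$ in $X\times X$. For $\q\in X$, consider the projection
\[
\{(W,gW)\mid W\in\g\}\longrightarrow\g/\q\oplus\g/g\q .
\]
Its image is the tangent space of the graph of $g$, of dimension $n$. Let $\rho(g,\q)>0$ be its $n$-th largest singular value.

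If $b,b'$ range over a compact subset of $\Int(\g)$, replacing $(g,\q)$ by $(b'gb^{-1},b\q)$ changes $\rho$ and the distances by bounded factors. We call this a \emph{bounded change}.

\begin{lemma}\label{lem:model}
For every $\delta>0$ there is $\epsilon>0$ with the following property. For all $g\in\Int(\g)$ and $z\in X$, some point $z'$ satisfies $d_g(z,z')<\delta$ and $\rho(g,z')\geq\epsilon$.
\end{lemma}

\begin{proof}
Call a sequence $(g_k,z_k)$ \emph{degenerate} if, for some $\delta>0$, the supremum of $\rho(g_k,\cdot)$ on the $d_{g_k}$-ball of radius $\delta$ about $z_k$ tends to zero. This property survives passing to subsequences, bounded changes, and moving $z_k$ by at most $\delta/2$. We must show that no degenerate sequence exists.

Suppose that one does. By the Cartan decomposition and a bounded change, we may assume that $g_k=a_k=e^{\ad H_k}$ with $H_k\in\mathfrak a^+$, and that each simple root either vanishes on every $H_k$ or tends to infinity along $(H_k)$. Choose $H\in\mathfrak a^+$ on which exactly the same simple roots vanish, and use the notation of Proposition~\ref{prop:DKV}. Then $a_k$ is the identity on $\mathfrak l$ and on $F$. Also $a_k\to0$ on $\mathfrak n^-$, and $a_k^{-1}\to0$ on $\mathfrak n^+$.

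Consider all degenerate sequences $(a_k,z_k)$, along subsequences of $(a_k)$, for which
\[
z_k\to n^-c,\qquad a_kz_k\to n^+c',\qquad\text{with } n^\pm\in N^\pm\text{ and } c,c'\in F .
\]
Choose one with $\phi(c)$ maximal. The elements $b_k=(n^-)^{-1}a_k^{-1}(n^+)^{-1}a_k$ satisfy $b_k\to(n^-)^{-1}$ and $a_kb_ka_k^{-1}\to(n^+)^{-1}$. So replacing $z_k$ by $b_kz_k$ is a bounded change, after which $z_k\to c$ and $a_kz_k\to c'$.

If $c=c'$, we reach a contradiction directly. The subspaces $\{(W,a_kW)\}$ converge to
\[
\{(W^-+W^0,\;W^0+W^+)\mid W^\pm\in\mathfrak n^\pm,\ W^0\in\mathfrak l\},
\]
whose image in $T_cX\oplus T_cX$ has dimension $n$. So $\rho(a_k,z_k)$ does not tend to zero.

Suppose now that $c\neq c'$. In linear coordinates at $c'$, the $N^+$-orbit of $c'$ is transverse to $\{x^+=0\}$. Hence there are $n_k\to1$ in $N^+$ with $n_ka_kz_k\in\{x^+=0\}$. Replace $z_k$ by $a_k^{-1}n_ka_kz_k$, which is again a bounded change and keeps both limits. The forward $h^t$-orbit of $a_kz_k$ now has length tending to zero. It converges to a point $c'_k\in F$, and $c'_k\to c'$. Since $a_k$ commutes with $h^t$ and fixes $c'_k$, the forward orbit of $z_k$ converges to $c_k'$ as well.

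Take a small closed box about $c$ in linear coordinates, not containing $c'$. The orbit of $z_k$ must leave it; let $z'_k$ be the exit point. The flow is diagonal, so the orbit from $z_k$ to $z_k'$ is as short as we like if the box is small. Its image under $a_k$ has length tending to zero. Hence $(a_k,z'_k)$ is degenerate.

Along a subsequence, $z'_k\to z'=(0,0,x^+)$ with $x^+\neq0$, and $a_kz'_k\to c'$. The backward orbit of $z'$ tends to $c$. Writing $z'\in N^-c''$ with $c''\in F$, its forward orbit tends to $c''$. So $\phi(c'')>\phi(c)$, against the choice of $c$.
\end{proof}

\subsection{Conclusion}

In the rest of this section, $M$ is closed.

\begin{proposition}\label{prop:diam}
There is $v>0$ such that, for every $f\in\Aut(M)$, each unit ball for the induced Riemannian metric of $\Gamma_f$ has volume at least $v$. Consequently, the intrinsic diameter of $\Gamma_f$ is at most $C\vol(\Gamma_f)$.
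\end{proposition}

\begin{proof}
Let $E_x=\{(W,f_xW)\}\subset\A_x\oplus\A_{f(x)}$. The map $\pi\oplus\pi$ sends $E_x$ onto the tangent space of $\Gamma_f$. Let $\rho(f,x)$ be its $n$-th singular value on $E_x$. By \eqref{eq:equiv}, $E$ is parallel along $\Gamma_f$.

Fix a small $\delta$, depending only on $M$. Up to isometric identifications, $f_x$ is an element of $\Int(\g)$. So Lemma~\ref{lem:model} gives a curve in $X_x$, starting at $\cP_x$, such that both it and its image under $f_x$ are shorter than $\delta$, and such that $\rho\geq\epsilon$ at its endpoint. These two curves are the developments of short curves $c$ and $fc$ in $M$. The transports along $c$ and $fc$ are bounded. Hence, within distance $1/2$ of any point of $\Gamma_f$, there is a point where $\rho(f,\cdot)\geq\epsilon'$, with $\epsilon'$ independent of $f$.

Work in a chart of $M\times M$ around that point, with local trivializations of $\A$. Along a curve of length $r$ in $\Gamma_f$, the space $E$ and the map $\pi\oplus\pi$ change by $O(r)$. So the tangent plane of $\Gamma_f$ changes by $O(r/\epsilon')$. For a suitable $r<1/2$, independent of $f$, the orthogonal projection to the initial tangent plane is thus a local diffeomorphism on the intrinsic ball of radius $r$, distorting lengths by a factor of at most $2$. Since $\Gamma_f$ is complete, radial segments of length less than $r/2$ lift. So the image contains a disc of radius $r/2$, which gives $v$.

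For the diameter, place disjoint unit balls along a minimizing geodesic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro1}]
Suppose that \eqref{eq:main} fails. Then there are automorphisms $f_k$ with $V_k:=\vol(\Gamma_{f_k})=o(\log\|f_k\|)$, and $V_k\geq\vol(M)$. The volume density of $\Gamma_f$ over the first factor is at least $\|Df\|$, and over the second it is at least $\|Df^{-1}\|$. Therefore
\[
\int_M\big(\|Df_k\|+\|Df_k^{-1}\|\big)\leq2V_k .
\]
By Proposition~\ref{prop:diam}, any two points are joined by a curve $d$ with $\ell(d)+\ell(f_kd)\leq CV_k$. By \eqref{eq:transport} and \eqref{eq:equiv}, this also gives $\log\lambda_k\geq\log\|f_k\|-CV_k$. So $(f_k)$ is tame, and $M$ is uniformized by Theorem~\ref{thm:tame}. The last assertion follows from Proposition~\ref{prop:proper}.
\end{proof}

\begin{corollary}\label{cor:gap}
Suppose that $M$ is not uniformized. A discrete subgroup $\Lambda\subset\Aut(M)$ has at most $e^{CV}$ elements with $\vol(\Gamma_f)\leq V$. If $f$ lies in no compact subgroup, then $\max_{j\leq k}\vol(\Gamma_{f^j})\geq c\log k$ for some $c>0$.
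\end{corollary}

\begin{proof}
By \eqref{eq:main}, it suffices to bound the number of $f\in\Lambda$ with $\|f\|\leq R$ by a polynomial in $R$. In finitely many local trivializations, the pairs $(f(x_0),f_{x_0})$ fall into polynomially many cells of diameter $R^{-2}$. If $f$ and $f'$ fall into the same cell, apply \eqref{eq:equiv} to the short geodesic from $f(x_0)$ to $f'(x_0)$. It shows that $\|(f^{-1}f')_{x_0}\|$ is bounded independently of $R$. By Proposition~\ref{prop:proper}, each cell contains boundedly many elements.

A cyclic subgroup of a Lie group is either relatively compact or infinite and discrete. This gives the second statement.
\end{proof}

\begin{example}\label{ex:sharp}
\upshape
Following \cite{FraTG}, consider the metric $2dx_1dx_2+x_3^2dx_1^2+2dx_3dx_4$ on $\R^4$, whose Weyl tensor vanishes nowhere. The maps $\gamma=\diag(2,8,2,8)$ and $f=\diag(1,4,2,2)$ are commuting homotheties. So $f$ acts conformally on the closed manifold $M=(\R^4\setminus\{0\})/\langle\gamma\rangle$.

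At the fixed point $(1,0,0,0)$ we see that $\log\|f^k\|\geq ck$. If $\Delta$ is a compact fundamental shell for $\gamma$, then $f^k(\Delta)$ meets $O(k)$ translates $\gamma^j(\Delta)$. So $\Gamma_{f^k}$ is covered by $O(k)$ pieces of linear subspaces inside $\Delta\times\Delta$, and $\vol(\Gamma_{f^k})=O(k)$. Thus \eqref{eq:main} is sharp, even if one only wants to conclude flatness.

The same count works for a boost on the Lorentzian Hopf manifold $(\R^{1,n-1}\setminus\{0\})/\langle2\,\mathrm{Id}\rangle$. For a unipotent Lorentz transformation it gives $\vol(\Gamma_{f^k})=O(\log k)$. So the growth gap in Corollary~\ref{cor:gap} is sharp too.
\end{example}

\section{Essentiality}

A group of conformal transformations is \emph{essential} if no metric in the conformal class is invariant under it. We write $\Conf^\uparrow(M,g)$ for the conformal transformations of a spacetime that preserve its time orientation.

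\subsection{The Lichnerowicz conjecture}

D'Ambra and Gromov \cite{DG} asked whether a closed Lorentzian manifold with essential conformal group must be conformally flat. Partial answers in the real-analytic case include:
\begin{itemize}
\item finite fundamental group, by Melnick and Pecastaing \cite{MP};
\item dimension three, by Frances and Melnick \cite{FM3};
\item a local version for vector fields, by Dumitrescu, Frances, Melnick, Pecastaing and Zeghib \cite{DFMPZ}.
\end{itemize}
The variant for spacetimes without observer horizons is \cite[Conj.~1.3]{GZ}. It was proved there for conformally flat spacetimes with finite fundamental group and an essential element \cite[Thm.~5.10]{GZ}.

\subsection{Spacetimes without observer horizons}

A \emph{cone structure} is an open set $\mathcal C\subset TM$ whose fibers are non-empty convex cones. A curve is \emph{timelike} if its velocity lies in $\mathcal C$, and $x\ll y$ means that a timelike curve goes from $x$ to $y$. This relation is open and transitive.

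We call $\mathcal C$ \emph{spatially compact} if there is a proper smooth function $\mathsf t\colon M\to\R$ with $d\mathsf t>0$ on the non-zero vectors of $\overline{\mathcal C}$. As in \cite{GZ}, it has \emph{no observer horizons} if the past and the future of every inextendible timelike curve are all of $M$. We require no compatibility between $\mathcal C$ and the parabolic geometry.

\begin{proof}[Proof of Theorem~\ref{thm:intro2}]
Suppose that $\mathcal G$ does not act properly. Then there are $f_k\in\mathcal G$, with no convergent subsequence, and points $x_k$ such that $x_k$ and $f_k(x_k)$ converge. We check Definition~\ref{def:tame} with bounded $L_k$. Note that in each slab $\{|\mathsf t|\leq a\}$, the length of a timelike curve is at most a constant times the increase of $\mathsf t$ along it.

(i) A timelike vector field on which $d\mathsf t=1$ splits $M$ as $\R\times\Sigma$, with $\Sigma$ compact. Each line $\R\times\{y\}$ eventually enters the future of any given point, and similarly for the past. By openness of $\ll$ and compactness, for each $a$ there is $b$ such that $x$ and $y$ are related by $\ll$, in one order or the other, whenever $|\mathsf t(x)|\leq a$ and $|\mathsf t(y)|\geq b$. This is the total timelike connectedness of \cite[Lem.~2.5]{GZ}. Hence, if $y_k,y_k'$ are unrelated and $f_k(y_k)$ is bounded, then $f_k(y_k')$ is bounded.

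Given $z\in M$, pick $z'\neq z$ on the same level of $\mathsf t$. By the length bound, all points near $z$ are unrelated to $z'$. Since $M$ is connected, any two points of a compact set are therefore linked by a chain of bounded size in which consecutive points are unrelated. Starting the chain at $x_k$ shows that $f_k(K)$ is uniformly bounded for each compact $K$. Starting it at $f_k(x_k)$ does the same for $f_k^{-1}$.

(ii), (iii) Cover a compact connected set by finitely many coordinate cubes in which all coordinate vector fields are timelike. The maps $f_k^{\pm1}$ send coordinate segments to timelike curves in a fixed slab. These have uniformly bounded length. Fubini's theorem gives (ii), and concatenating coordinate segments gives (iii).

Finally, $\|(f_k)_{x_k}\|\to\infty$ by Proposition~\ref{prop:proper}, so $\lambda_k\to\infty$ by (iii) and \eqref{eq:equiv}. Theorem~\ref{thm:tame} applies.
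\end{proof}

\begin{theorem}\label{thm:NOH}
Let $(M,g)$ be a causal spacetime of dimension $n\geq3$ without observer horizons. Then $\Conf^\uparrow(M,g)$ is essential if and only if $(M,g)$ is conformal to the Einstein static universe $\R\times\bS^{n-1}$.
\end{theorem}

\begin{proof}
We use two facts from \cite{GZ}. First, $M$ is globally hyperbolic with compact Cauchy surfaces \cite[Lem.~2.5]{GZ}, so its future cones form a spatially compact cone structure. Second, $\Conf^\uparrow(M,g)$ is essential exactly when it acts non-properly \cite[Prop.~5.3]{GZ}.

If the group is essential, Theorem~\ref{thm:intro2} gives $M=(\R\times\bS^{n-1})/\Lambda$. The universal cover of a Cauchy surface is then an $(n-1)$-manifold homotopy equivalent to $\bS^{n-1}$. So it is compact, and $\Lambda$ is finite.

We finish as in \cite[Thm.~5.10]{GZ}. After conjugation, $\Lambda$ lies in the maximal compact subgroup $\OG(n)$, and it acts freely on $\bS^{n-1}$. If $\Lambda\neq1$, its fixed subspace in $\R^{2,n}$ is exactly the negative definite coordinate plane. The time-orientation preserving normalizer of $\Lambda$ preserves this plane, so it lies in $\R\times\OG(n)$. Hence $\Conf^\uparrow(M,g)$ preserves the product metric, a contradiction.

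Conversely, a non-trivial homothety of Minkowski space extends to the Einstein static universe. It has a fixed point at which it is not isometric, so it is essential.
\end{proof}

\subsection{Closed spacetimes}

In Lorentzian signature, first derivatives control the volume of the graph.

\begin{corollary}\label{cor:lor}
Let $(M,g)$ be a closed Lorentzian manifold of dimension $n\geq3$ that is not conformal to a quotient of the Einstein static universe. Then every conformal transformation $f$ satisfies
\[
\log\|f\|\leq C\Big(1+\int_M\big(\|Df\|+\|Df^{-1}\|\big)\Big).
\]
\end{corollary}

\begin{proof}
Up to bounded factors, the singular values of $Df$ are $\sigma e^{l},\sigma,\dots,\sigma,\sigma e^{-l}$, with $l\geq0$. So the volume density of $\Gamma_f$ is at most a constant times $1+\sigma^n+\sigma e^l+\sigma^{n-1}e^l$. The first two terms have bounded integral, and the third is comparable to $\|Df\|$. By a change of variables, the integral of the last is comparable to $\int\|Df^{-1}\|$. Apply \eqref{eq:main}.
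\end{proof}

Suppose now that every point of a closed spacetime lies on a closed timelike curve, and that there is a closed $1$-form $\theta$ that is positive on future-directed causal vectors. Such spacetimes form Suhr's class A \cite{Suh}.

\begin{corollary}\label{cor:classA}
Let $(M,g)$ be of class A and satisfy the hypotheses of Corollary~\ref{cor:lor}. Then, for any norm on $H^1(M,\R)$ and all $f\in\Conf^\uparrow(M,g)$,
\[
\log\|f\|\leq C\big(\|f^*[\theta]\|+\|(f^{-1})^*[\theta]\|+1\big).
\]
In particular, $\Conf^\uparrow(M,g)$ acts on $H^1(M,\R)$ with compact kernel, and its identity component is compact and inessential.
\end{corollary}

\begin{proof}
For $v$ in a compact set of future timelike vectors, $\|Df\|\leq C|Df(v)|\leq C'\theta(Df(v))$. Hence the integral of $\|Df\|$ along a smooth closed timelike curve $c$ is at most $C\langle f^*[\theta],[c]\rangle$, uniformly for curves $C^1$-close to $c$. Finitely many families of such curves sweep out $M$ submersively. Fubini's theorem gives $\int_M\|Df\|\leq C\|f^*[\theta]\|$, and likewise for $f^{-1}$. Now apply Corollary~\ref{cor:lor} and Proposition~\ref{prop:proper}. A compact group is inessential, by averaging.
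\end{proof}

\begin{remark}
\upshape
Theorem~\ref{thm:intro2} also applies to causal structures modeled on an irreducible symmetric cone of rank at least two, such as the cone of positive definite matrices. These carry a canonical parabolic geometry \cite[\S3.1]{CS}, whose model is the Shilov boundary of the associated tube domain. If such a structure is spatially compact, has no observer horizons and has non-proper automorphism group, then it is uniformized by that Shilov boundary.
\end{remark}

\end{document}
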